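# An unbounded improvement of Whitney's embedding theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $e(n)$ be the least $N$ such that every closed smooth $n$-manifold embeds in $\mathbb R^N$, and let $\alpha(n)$ be the number of ones in the binary expansion of $n$. The embedding conjecture predicts $2n-e(n)=\alpha(n)-1$. We prove that $2n-e(n)$ tends to infinity exactly when $\alpha(n)$ does, and that $2n-e(n)\ge(\frac12-o(1))\alpha(n)$ on a set of dimensions of density one.

## 1. Introduction

### Previous results

Whitney proved $e(n)\le 2n$. Products of projective spaces $\mathbb{RP}^{2^i}$ show that
$$e(n)\ge 2n-\alpha(n)+1,\tag{1.1}$$
and the embedding conjecture asserts equality [Sk, §2]. The best known results are as follows.

- If $n$ is not a power of two, then $e(n)\le 2n-1$. This rests on Haefliger–Hirsch [HH] and Massey [Ma]; see [Sk, Theorem 2.3].
- Bausum [Ba] and Thomas [Th] obtained embeddings in $\mathbb R^{2n-2}$ under further hypotheses.
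- R. L. W. Brown [Br] proved the conjecture up to cobordism.
- R. L. Cohen [Co] proved that every closed $n$-manifold, $n\ge2$, *immerses* in $\mathbb R^{2n-\alpha(n)}$.

The general theorems that save more dimensions assume high connectivity, even for stably parallelizable manifolds [DS]. To my knowledge, $e(n)\le 2n-3$ was not known for any $n$. In particular, it was open whether $2n-e(n)$ is bounded.

### New results

Let $\alpha^*(n)$ be the largest $w$ such that $\alpha(m)\ge w$ for all $m$ with $n\le m\le n+w$. For example, $\alpha^*(n)=\alpha(n)$ if $n$ is divisible by a power of two larger than $\alpha(n)$.

**Theorem A.** *For all $n\ge1$,*
$$e(n)\le 2n-\lfloor \alpha^*(n)/2\rfloor+5 .$$

**Theorem B.** *Let $d\ge0$ and $b\ge(2d+10)\,2^{2d+12}$. A closed smooth $n$-manifold that immerses in $\mathbb R^{2n-b}$ embeds smoothly in $\mathbb R^{2n-d}$.*

**Corollary C.**

1. *For $n$ in a set of density one,*
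$$\tfrac12\alpha(n)-O(\log\log n)\le 2n-e(n)\le\alpha(n)-1,$$
*and $2n-e(n)$ has order of magnitude $\log n$.*
2. *As $\alpha(n)\to\infty$, we have $2n-e(n)\ge(\frac12-o(1))\log_2\alpha(n)$. Hence, along any sequence of dimensions, $2n-e(n)\to\infty$ if and only if $\alpha(n)\to\infty$.*
3. *Every closed stably parallelizable $n$-manifold embeds in Euclidean space of dimension $2n-(\frac12-o(1))\log_2n$.*

Only part 2 uses Cohen's theorem.

These results settle the boundedness question and determine the order of $2n-e(n)$ in almost all dimensions. They do not prove the exact conjecture. A factor of two remains, and in exceptional dimensions such as $n=2^r-1$ we obtain only the weaker bound of part 2.

### Method

Klein [Kl], building on Connolly and Williams, expressed the obstruction to embedding a highly connected complex as a stable class in a quadratic construction on its Spanier–Whitehead dual. That class depends only on the homotopy type of the complex.

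We use the same kind of class, taken modulo the diagonal. Haefliger's theorem then makes it a complete obstruction for manifolds, with no connectivity hypothesis. The class is the value of a natural transformation defined on all finite complexes with coefficients. We never compute it. Instead we show that *every* natural transformation of its type vanishes.

The function $\alpha$ enters, as in Massey's work, through the degrees of Steenrod operations on a class of low degree.

### Conventions

We work in $\infty$-categories, so natural transformations are homotopy coherent. Let $\mathcal S$ be the $\infty$-category of unbased finite complexes. Write $\mathbb S$ for the sphere spectrum and $H=H\mathbb F_2$. Homology has coefficients in $\mathbb F_2$ unless stated otherwise.

A spectrum is *$p$-connective* if $\pi_i=0$ for $i<p$. Categories of spectrum-valued functors carry the pointwise $t$-structure, and $\operatorname{map}$ denotes the mapping spectrum. Functors to abelian groups are regarded as functors to Eilenberg–Mac Lane spectra. We use the standard estimate:

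**(1.2)** If $X$ is $p$-connective and $p\ge1$, the fibre of $\Sigma^\infty\Omega^\infty X\to X$ is $2p$-connective.

A $C_2$-spectrum means a spectrum with $C_2$-action. Put $D_2X=(X\wedge X)_{hC_2}$. Let $\sigma$ be the sign representation and $\epsilon\colon S^0\to S^\sigma$ the inclusion.

A filtration is a sequence $X=F^0X\leftarrow F^1X\leftarrow\cdots$, with *layers* $\operatorname{gr}^iX=F^iX/F^{i+1}X$. Smash products are filtered by
$$F^j(X\wedge X')=\operatorname*{colim}_{i+i'\ge j}F^iX\wedge F^{i'}X',$$
so that $\operatorname{gr}$ is symmetric monoidal.

## 2. The obstruction

A *coefficient system* on $K\in\mathcal S$ is a functor $V$ from $K$ to spectra. A morphism $(K,V)\to(K',V')$ consists of maps $f\colon K\to K'$ and $V\to f^*V'$. Define functors of $(K,V)$ by
$$E=\operatorname*{colim}_KV,\qquad C=\operatorname*{colim}_K\,(V\wedge V),\qquad Q=\operatorname{cofib}(C\to E\wedge E),$$
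$$G_k=(S^{k\sigma}\wedge Q)_{hC_2}\qquad(k\ge0).$$
The map $C\to E\wedge E$ is induced by the diagonal of $K$, and $C_2$ exchanges the factors.

The space $K\times K$ is obtained from its diagonal by attaching finitely many free $C_2$-cells. So $Q$ has a finite filtration by induced $C_2$-spectra, and the norm $G_k\to(S^{k\sigma}\wedge Q)^{hC_2}$ is an equivalence. Squaring therefore gives a natural based map
$$h_k\colon\Omega^\infty E\xrightarrow{\,x\mapsto x\wedge x\,}\Omega^\infty(E\wedge E)^{hC_2}\longrightarrow\Omega^\infty(S^{k\sigma}\wedge Q)^{hC_2}\simeq\Omega^\infty G_k .$$
For $z\in\pi_nE$, the class $h_k(z)\in\pi_nG_k$ corresponds to the equivariant map
$$S^n\xrightarrow{\epsilon^n}S^{n+n\sigma}=S^n\wedge S^n\xrightarrow{z\wedge z}E\wedge E\to Q\xrightarrow{\epsilon^k}S^{k\sigma}\wedge Q.\tag{2.1}$$
In particular $h_{k+1}(z)=\epsilon\,h_k(z)$.

For a closed smooth $n$-manifold $M$, take $K=M$ and $V=S^\nu$, where $\nu=\mathbb R^n-TM$. By Atiyah duality $E=\Sigma^nD(M_+)$, where $D$ is the Spanier–Whitehead dual. Let $[M]\in\pi_nE$ be dual to $M_+\to S^0$.

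**Proposition 2.1.**

(a) *If $2k\ge n+3$ and $h_k[M]=0$, then $M$ embeds smoothly in $\mathbb R^{n+k}$.*

(b) *If $M$ immerses in $\mathbb R^{n+k}$, then $h_k[M]$ lifts to $\pi_n(S^{k\sigma}\wedge E\wedge E)_{hC_2}$.*

*Proof.* Put $N=n+k$. Let $W\subset M\times M$ be the complement of an open invariant tubular neighbourhood of the diagonal. Atiyah duality identifies $C\to E\wedge E\to Q$, equivariantly, with the smash product of $S^{n+n\sigma}$ and
$$D\big((M\times M)/W\big)\to D\big((M\times M)_+\big)\to D(W_+).$$
By (2.1), $h_k[M]$ corresponds to the stable equivariant map $W_+\to S^0\to S^{N\sigma}$. This is the stable cohomotopy Euler class of the sphere bundle $W\times_{C_2}S(N\sigma)\to W/C_2$.

(a) An $S^{N-1}$-bundle over a complex of dimension at most $2N-3$ has a section if and only if this class vanishes (Becker, Larmore; see [KW, §3]). Since $k\ge2$, we have $2n\le 2N-3$. We thus obtain an equivariant map $M\times M\setminus\Delta\simeq W\to S^{N-1}$. Haefliger's theorem [Ha] says that, for $2N\ge3(n+1)$, the existence of such a map implies that $M$ embeds smoothly in $\mathbb R^N$.

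(b) The boundary map $Q\to\Sigma C$ is dual to $(M\times M)/W\to\Sigma W_+$, which factors through $\Sigma(\partial W)_+$. The norm is also an equivalence for $D(\partial W_+)$ and its representation suspensions. So it suffices to show that the Euler class vanishes over $\partial W/C_2$. Now $\partial W$ is the unit tangent bundle of $M$ with the antipodal action, and the derivative of the immersion gives an equivariant map $\partial W\to S^{N-1}$. ∎

## 3. A vanishing theorem for homology functors

Regard $H_m$ as a functor on $\mathcal S$. Call a spectrum-valued functor $\Psi$ on $\mathcal S$ *$m$-null* if $\operatorname{map}(H_m,\Psi)=0$. This property is preserved by shifts, extensions and retracts.

A functor from $\mathcal S$ to $\mathbb F_2$-vector spaces has *weight $\le c$* if it is a retract of a finite sum of functors
$$H_{j_1}\otimes\cdots\otimes H_{j_r},\qquad r\ge0,\quad j_1+\cdots+j_r\le c .$$
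For $c<0$ this means that the functor is zero. Weights add under tensor product.

**Proposition 3.1.** *If $\alpha(m)>c$, every functor of weight $\le c$ is $m$-null.*

The proof combines Serre's calculation [Se] with the principle, due to Dold–Puppe [DP] and Pirashvili, that a tensor product of reduced functors is stably trivial. Compare the calculation for symmetric powers in [FLS].

*Proof.* It suffices to treat $H_{j_1}\otimes\cdots\otimes H_{j_r}$ with $\sum j_i<\alpha(m)$. In particular $m>0$.

For a contravariant functor $N$ from $\mathcal S$ to spectra, write
$$\langle N\rangle=\int^{K\in\mathcal S}N(K)\wedge H_m(K).$$
This construction preserves colimits and connectivity, and commutes with smashing with a fixed spectrum. Every space $P$ is a filtered colimit of finite complexes, so the Yoneda lemma gives, naturally in $P$,
$$\langle\Sigma^\infty_+\operatorname{Map}(-,P)\rangle=H_m(P).\tag{3.1}$$
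If $(-)^\vee$ denotes Brown–Comenetz duality, then $\operatorname{map}(H_m,N^\vee)=\langle N\rangle^\vee$. So we must prove
$$\langle H^{j_1}\otimes\cdots\otimes H^{j_r}\rangle=0.\tag{3.2}$$
For $r=0$ this follows from (3.1) with $P$ a point. Assume $r\ge1$.

*Step 1.* Let $S^p_\bullet=\Delta^p/\partial\Delta^p$, with $p\ge1$. Let $U_\bullet$ be its reduced $\mathbb F_2$-linearization, which is zero in simplicial degrees below $p$. If $\Phi$ is a functor of vector spaces with $\Phi(0)=0$, then $\Phi(U_\bullet)$ is $p$-connective. In particular $\widetilde H_a(K(U_\bullet,j))$ is $p$-connective. We claim that it is $2p$-connective if $\alpha(a)>j$.

For $j=0$ it is zero. For $j\ge1$, Serre's theorem says that $H^*K(U,j)$ is naturally the symmetric algebra on copies of $U^*$, one for each admissible monomial $Sq^J$ of excess less than $j$. Write $J=(i_1,i_2,\dots)$ and $x_l=i_l-2i_{l+1}\ge0$. The corresponding generators have degree
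$$d_J=\Big(j-\sum_l x_l\Big)+\sum_l x_l2^l.$$
This is a sum of $j$ powers of two, so $\alpha(d_J)\le j$.

Thus $H_aK(U,j)$ is a finite sum of products of divided powers $\bigotimes_J\Gamma^{y_J}U$ with $\sum y_Jd_J=a$. If $\alpha(a)>j$, then in each product either two of the $y_J$ are positive, or the only positive one, $y$, is not a power of two. In the latter case $\binom yi$ is odd for some $0<i<y$, so $\Gamma^y$ is a retract of $\Gamma^i\otimes\Gamma^{y-i}$. In both cases the product is a retract of $\Phi_1\otimes\Phi_2$ with $\Phi_1(0)=\Phi_2(0)=0$. The claim follows from the Eilenberg–Zilber theorem.

*Step 2.* Put $X_j(K)=\tau_{\ge0}\operatorname{map}(\Sigma^\infty_+K,\Sigma^jH)$ and
$$N=X_{j_1}\wedge\cdots\wedge X_{j_r},\qquad N_p=\bigwedge_{i=1}^r\Sigma^{-p}\Sigma^\infty\Omega^\infty\Sigma^pX_{j_i}.$$
By (1.2), the fibre of $N_p\to N$ is $p$-connective. Since $\Omega^\infty$ commutes with realizations of connective spectra,
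$$\Omega^\infty\Sigma^pX_j(K)=\big|\Omega^\infty(S^p_\bullet\wedge X_j(K))\big|=\big|\operatorname{Map}(K,K(U_\bullet,j))\big| .$$
A smash product of based spaces is the total cofibre of the cube of their partial products. Hence (3.1) and the Künneth formula give
$$\langle N_p\rangle=\Sigma^{-rp}\bigoplus_{m_1+\cdots+m_r=m}\Big|\bigotimes_{i=1}^r\widetilde H_{m_i}K(U_\bullet,j_i)\Big| .$$
As $\alpha$ is subadditive, each summand has an index $i$ with $\alpha(m_i)>j_i$. By Step 1, $\langle N_p\rangle$ is $p$-connective. So $\langle N\rangle$ is $p$-connective for every $p$, and therefore zero.

*Step 3.* The relative smash product $N'=X_{j_1}\wedge_H\cdots\wedge_HX_{j_r}$ is a colimit of functors $N\wedge H^{\wedge i}$, so $\langle N'\rangle=0$. We have $\pi_0N'=H^{j_1}\otimes\cdots\otimes H^{j_r}$. The finitely many other homotopy groups of $N'$ are finite sums of such products with smaller total degree. Induction on $\sum j_i$ proves (3.2). ∎

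**Corollary 3.2.** *Suppose $U$ has weight $\le u$ and $P$ has weight $\le v$, with $2u+v<\alpha(m)$. Then $P\otimes U$ and $P\otimes\operatorname{Sym}^2U$ are $m$-null.*

*Proof.* We may assume $u\ge0$, so $P\otimes U$ and $P\otimes U\otimes U$ are $m$-null. Over $\mathbb F_2$ there are natural exact sequences
$$0\to U\to\operatorname{Sym}^2U\to\Lambda^2U\to0,\qquad0\to\Lambda^2U\to U\otimes U\to\operatorname{Sym}^2U\to0 .$$
They show that $\operatorname{map}(H_m,P\otimes\operatorname{Sym}^2U)$ is equivalent to its own suspension. It has no homotopy in positive degrees, so it is zero. ∎

## 4. Towers of coefficient systems

The normal bundle twists the homology of $M$, so Proposition 3.1 does not apply directly. We handle the twisting by making it a variable.

Define $\infty$-categories $\mathcal X_p$ inductively. Each object will determine a pair $(K,V_p)$, and we write $E_p=\operatorname{colim}_KV_p$. Start with $\mathcal X_{-1}=\mathcal S$ and $V_{-1}=0$. Let $\mathcal X_p$ be the comma category whose objects consist of

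- an object of $\mathcal X_{p-1}$;
- a $(-p)$-connective $H$-module $Y_p$ with finite homotopy groups;
- a map of spectra $\kappa_p\colon E_{p-1}\to\Sigma Y_p$.

Morphisms are $H$-linear on $Y_p$. The map $\kappa_p$ is adjoint to a map from $V_{p-1}$ to the constant system $\Sigma Y_p$. Let $V_p$ be its fibre.

Fix $\ell$ and put $\mathcal X=\mathcal X_\ell$ and $V=V_\ell$. The filtration $F^pV=\operatorname{fib}(V\to V_{p-1})$ has constant layers $Y_0,\dots,Y_\ell$. The induced filtration of $E$ has layers
$$Z_p=K_+\wedge Y_p .$$

Let $\mathcal Y_t$ be the $\infty$-category of $t$-connective $H$-modules with finite homotopy groups.

**Lemma 4.1.** *Let $0\le p\le\ell$ and $g=t+p\ge0$. The functor*
$$R\colon\mathcal X\to\mathcal S\times\mathcal Y_t,\qquad R=(K,\tau_{\ge t}Y_p),$$
*has a left adjoint $L$, and $L(K,X)$ has underlying complex $K$. For fixed $X$, evaluate $H_v(Y_i)$ and $H_v(Z_i)$ on $L(K,X)$. The resulting functors of $K$ have weight $\le v+i-g$.*

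*Proof.* Define $L(K,X)$ by $Y_i=0$ for $i<p$, by $Y_p=X$, and by
$$Y_i=\Sigma^{-1}H\wedge E_{i-1}\qquad(i>p),$$
with $\kappa_i$ the unit map. Inductively $Y_i$ and $E_i$ are $(g-i)$-connective with finite homotopy groups, so this is an object of $\mathcal X$.

Consider a morphism from $L(K,X)$ to an object with data $K',Y'_i$. Through stage $p$, it consists of a map $K\to K'$ and an $H$-linear map $X\to Y'_p$. At each later stage the space of extensions is contractible, since $\Sigma Y_i$ is the free $H$-module on $E_{i-1}$. So $L$ is left adjoint to $R$.

We prove the weight bound by induction on $i$, together with the same bound for $H_v(E_i)$. It is clear for $i\le p$. For $i>p$,
$$H_v(Y_i)=\bigoplus_{a\ge0}H_a(H)\otimes H_{v+1-a}(E_{i-1}).$$
This gives the bound for $Y_i$, and the Künneth formula gives it for $Z_i$. In the cofibre sequence
$$Z_i\to E_i\to E_{i-1}\to\Sigma Z_i,$$
the last map, followed by the projection $\Sigma Z_i\to\Sigma Y_i=H\wedge E_{i-1}$, is the unit. It is therefore naturally split injective in homology. Hence $H_v(E_i)$ is a natural retract of $H_v(Z_i)$. ∎

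We also need truncations that are compatible with a filtration.

**Lemma 4.2.** *Let $X$ be a filtered spectrum-valued functor with $F^{\ell+1}X=0$.*

(a) *There is a map $X'\to X$, surjective on $\pi_n$, where $X'$ has a finite filtration with layers $\tau_{\ge n-i}\operatorname{gr}^iX$.*

(b) *There is a map $X\to X''$, injective on $\pi_n$, where $X''$ has a finite filtration with layers $\tau_{\le n+\ell-i}\operatorname{gr}^iX$.*

*Proof.* (a) We construct a filtered map by induction on $\ell$. Put $\bar X=X/F^\ell X$. Then $\bar X'$ is $(n-\ell+1)$-connective, so $\bar X'\to\bar X\to\Sigma\operatorname{gr}^\ell X$ lifts to $\Sigma\tau_{\ge n-\ell}\operatorname{gr}^\ell X$. Let $X'$ be the fibre of the lift. The cofibre $X/X'$ has layers $\tau_{<n-i}\operatorname{gr}^iX$, so its $\pi_n$ is zero.

(b) Apply this construction with $n+\ell+1$ in place of $n$. Then $X'$ is $(n+1)$-connective. Take $X''=X/X'$. ∎

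## 5. Vanishing of the obstruction

Let $I$ be the fibre of $\mathbb S\to H$. It is connective and of finite type. Give $\mathbb S$ the Adams filtration $F^a\mathbb S=I^{\wedge a}$, with layers $H\wedge I^{\wedge a}$, and call the resulting filtered spectrum $\mathbb A$.

A filtration of a coefficient system $V$ induces equivariant filtrations of $C$ and $E\wedge E$. Filter $Q$ by
$$F^jQ=\operatorname{cofib}\big(F^jC\to F^{j-1}(E\wedge E)\big),\qquad F^{-1}=F^0 .$$
Because of the shift, the induced map of layers is canonically null. So
$$\operatorname{gr}^jQ=\Sigma\operatorname{gr}^jC\ \vee\ \operatorname{gr}^{j-1}(E\wedge E).\tag{5.1}$$
This filters $G_k$. Define
$$T=G_k/F^{\ell+1}(\mathbb A\wedge G_k).$$

**Proposition 5.1.** *Let $0\le k\le n$ and $\ell\ge2$, and put $c=n-k+\ell$. Suppose that*
$$\alpha(m)>c\quad\text{for all } m \text{ with } n\le m\le n+2\ell.\tag{5.2}$$
*Then every natural based map $\Omega^\infty E\to\Omega^\infty T$ of functors on $\mathcal X$ is zero on $\pi_n$.*

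*Proof.* Take $E'\to E$ and $T\to T''$ from Lemma 4.2. It suffices to show that every natural based map $\Omega^\infty E'\to\Omega^\infty T''$ is null.

The functor $E'$ is $(n-\ell)$-connective, and $T''$ has no homotopy above degree $n+\ell$. Since $\alpha(n)>\ell$, we have $n\ge2^{\ell+1}-1>3\ell$. By (1.2), every map $\Sigma^\infty\Omega^\infty E'\to T''$ therefore factors through $E'$. So it suffices to prove $\pi_0\operatorname{map}(E',T'')=0$.

*The source.* The layers of $E'$ are $\tau_{\ge n-p}Z_p$, and
$$\pi_*Z_p=H_*(K)\otimes\pi_*Y_p .$$
Their covers in degrees above $n+\ell$ admit only null maps to $T''$. Using Postnikov towers, we are reduced to showing
$$\operatorname{map}\big(H_m(K)\otimes\pi_tY_p,\ T''\big)=0\tag{5.3}$$
for $0\le p\le\ell$, $t\ge-p$ and $n-p\le m+t\le n+\ell$.

Put $g=t+p\ge0$. Then $n-g\le m\le n+2\ell$. If $m\ge n$, then $\alpha(m)>c$. If $m<n$, subadditivity gives $\alpha(m)\ge\alpha(n)-g>c-g$. In both cases
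$$\alpha(m)>c-2g.\tag{5.4}$$

The source in (5.3) is $\Phi\circ R$, where $\Phi(K,X)=H_m(K)\otimes\pi_tX$. Since $L$ is left adjoint to $R$,
$$\operatorname{map}(\Phi\circ R,T'')=\operatorname{map}(\Phi,T''\circ L).$$
The right side is an end over $\mathcal Y_t$, hence a limit of spectra
$$\operatorname{map}\big(H_m\otimes\pi_tX',\ T''L(-,X)\big).$$
So it suffices to prove that $T''L(-,X)$ is $m$-null for each $X\in\mathcal Y_t$.

*The target.* Use (5.1) and the equivariant Thom isomorphism $H\wedge S^{k\sigma}\simeq\Sigma^kH$. They show that, for $0\le u\le\ell$, the layer $\operatorname{gr}^uT$ is a finite sum of functors
$$\Sigma^{k+\delta}H\wedge I^{\wedge a}\wedge B,\qquad\delta\in\{0,1\}.$$
Here $B$ is one of
$$Z_i\wedge Z_{i'},\quad K_+\wedge Y_i\wedge Y_{i'}\quad(i<i'),\qquad D_2Z_i,\quad K_+\wedge D_2Y_i\quad(i=i'),$$
with $i+i'\le u$. The corresponding layer of $T''$ is truncated above degree $n+\ell-u$. Hence $T''$ is built by finitely many shifts and extensions from functors $H_v(B)$ with $v\le c-u$. In particular
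$$v+i+i'\le c.\tag{5.5}$$

Now evaluate on $L(K,X)$. In the first two cases, Lemma 4.1 and (5.5) show that $H_v(B)$ has weight $\le c-2g$. It is $m$-null by (5.4) and Proposition 3.1.

For the other two cases, recall that the homotopy orbit spectral sequence for $H_*(D_2Z)$ collapses. For bounded below $Z$, it gives $H_v(D_2Z)$ a finite natural filtration whose quotients are sums of
$$H_b Z\otimes H_{b'}Z\quad(b+b'=v),\qquad\operatorname{Sym}^2H_bZ\quad(2b=v),\qquad H_bZ\quad(2b<v).$$
For $Z=Z_i$ or $Y_i$, the functor $H_bZ$ has weight $\le b+i-g$. In the case $B=K_+\wedge D_2Y_i$ there is a further factor $H_j(K)$, of weight $\le j$, and $v$ is replaced by $v-j$. By (5.4) and (5.5), Proposition 3.1 or Corollary 3.2 applies to every quotient. So $H_v(B)$ is again $m$-null. ∎

Call $V$ *admissible* if its values are connective finite spectra and $H\wedge V$ is a constant system of $H$-modules. By the Thom isomorphism, $S^\xi\wedge X$ is admissible whenever $\xi$ is a virtual vector bundle of rank zero and $X$ is a connective finite spectrum. No orientability of $\xi$ is needed.

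**Proposition 5.2.** *Assume the hypotheses of Proposition 5.1, with $\ell=2s-1$. If $V$ is admissible and $z\in\pi_nE$, then $h_k(z)$ has mod $2$ Adams filtration at least $s$.*

*Proof.* Put $A_p=\mathbb S/I^{\wedge(p+1)}$. The tower $\{A_p\}$ is the tower of partial totalizations of the cosimplicial ring $H^{\wedge(\bullet+1)}$ [MNN, Proposition 2.14]. It is therefore a tower of $E_\infty$-rings.

Filter $V$ by $V\wedge I^{\wedge i}$, and give $V\wedge A_p$ the quotient filtration. Since $V$ is admissible, the tower $V\wedge A_0\leftarrow\cdots\leftarrow V\wedge A_\ell$ defines an object of $\mathcal X$. The map $V\to V\wedge A_\ell$ is an equivalence on layers $0,\dots,\ell$, so it induces an equivalence on $T$. By Proposition 5.1 and the naturality of $h_k$, the class $h_k(z)$ lifts to $F^{2s}(\mathbb A\wedge G_k)$.

We compare this filtration with the Adams filtration. The unit $Q(V)\to A_p\wedge Q(V)$ factors, equivariantly and compatibly in $p$, as
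$$Q(V)\to Q(V\wedge A_p)=A_p\wedge A_p\wedge Q(V)\to A_p\wedge Q(V).$$
Since $F^{p+1}(V\wedge A_p)=0$, we have $F^{2p+2}Q(V\wedge A_p)=0$. We obtain a map of towers $Q/F^{2p+2}Q\to A_p\wedge Q$ under $Q$. Taking fibres and then twisted homotopy orbits gives compatible maps over $G_k$,
$$F^jG_k\to I^{\wedge\lfloor j/2\rfloor}\wedge G_k .$$

If $a+j\ge2s$, then $a+\lfloor j/2\rfloor\ge s$. So $F^{2s}(\mathbb A\wedge G_k)\to G_k$ factors through $F^s(\mathbb A\wedge\mathbb A)\wedge G_k$. A smash product of Adams resolutions is an Adams resolution, so the transition maps of $\mathbb A\wedge\mathbb A$ are zero in homology. Thus $h_k(z)$ factors through a composite of $s$ maps that are zero in homology. ∎

One more dimension kills a class of high Adams filtration.

**Lemma 5.3.** *Let $V$ be admissible. If $y\in\pi_nG_k$ has Adams filtration at least $s$ and $n-k<2s-3$, then $\epsilon y=0$ in $\pi_nG_{k+1}$.*

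*Proof.* Let $\theta\colon\mathbb S\to\Sigma^\infty_+C_2\to\mathbb S$ be the transfer followed by the fold map. Its underlying degree is $2$. The cofibre sequence $C_{2+}\to S^0\to S^\sigma$ shows that $\epsilon\theta=0$. Hence $\epsilon\colon G_k\to G_{k+1}$ factors through
$$\Theta=(\mathbb S/\theta\wedge S^{k\sigma}\wedge Q)_{hC_2},$$
which is $k$-connective and of finite type.

The only homotopy group of $H\mathbb Z\wedge\mathbb S/\theta$ is $\pi_0=\mathbb F_2$, so this $C_2$-spectrum is $H$ with trivial action. Therefore $H_*(\Theta;\mathbb Z)\cong H_*(G_k;\mathbb F_2)$ is killed by $2$. It follows that $H^*\Theta$ is free over the exterior algebra on $Sq^1$. It also follows that the homotopy groups of $\Theta$ are finite $2$-groups, so the Adams spectral sequence converges to them.

Adams's vanishing theorem [Ad, §2] implies the following. If a module $N$ over the Steenrod algebra is free over the exterior algebra on $Sq^1$ and is zero below degree $k$, then $\operatorname{Ext}^{i,j}(N,\mathbb F_2)=0$ for $j-i<k+2i-3$. So $\pi_n\Theta$ has no nonzero element of filtration at least $s$. ∎

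**Theorem 5.4.** *Let $d\ge0$ and $\alpha^*(n)\ge2d+10$. For every finite complex $K$, every admissible $V$ and every $z\in\pi_nE$, we have $h_{n-d}(z)=0$.*

*Proof.* Take $k=n-d-1$, $s=\lfloor d/2\rfloor+3$ and $\ell=2s-1\le d+5$. Then $c\le2d+6$ and $2\ell\le2d+10$, so (5.2) holds. By Proposition 5.2, $h_k(z)$ has Adams filtration at least $s$. Since $n-k=d+1<2s-3$, Lemma 5.3 gives $h_{k+1}(z)=0$. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** Put $d=\lfloor\alpha^*(n)/2\rfloor-5$. If $d\le0$, the statement follows from Whitney's theorem. Otherwise Theorem 5.4 gives $h_{n-d}[M]=0$ for every closed $n$-manifold $M$. Also $n\ge2^{2d+10}-1\ge2d+3$, so $2(n-d)\ge n+3$. By Proposition 2.1(a), $M$ embeds in $\mathbb R^{2n-d}$. ∎

For Theorem B we apply Theorem 5.4 to a skeleton of $M$, whose dimension we are free to choose.

**Lemma 6.1.** *Let $\alpha^*(m)\ge2d+10$. Let $K$ be a finite complex of dimension at most $m$, and let $V=S^\xi$ with $\xi$ of rank zero. Then*
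$$E\wedge E\to Q\xrightarrow{\epsilon^{2m-d}}S^{(2m-d)\sigma}\wedge Q$$
*is equivariantly null.*

*Proof.* The finite spectrum $X=\Sigma^mDE$ is connective, so $V\wedge X$ is admissible. We have
$$E(V\wedge X)=E\wedge X,\qquad Q(V\wedge X)=Q\wedge S^{m+m\sigma}\wedge D(E\wedge E).$$
Let $z\in\pi_m(E\wedge X)$ be the coevaluation. Then $z\wedge z$ is the coevaluation of $E\wedge E$. By (2.1), $h_{m-d}(z)$ is adjoint to the map in the statement, and it vanishes by Theorem 5.4. ∎

**Proof of Theorem B.** Put $w=2d+10$. Choose $r$ with $w<2^r\le2w$, and let $m=2^r(2^w-1)$. Then $\alpha^*(m)=w$ and $2m+1\le w\,2^{w+2}\le b$. So $M$ immerses in $\mathbb R^{n+k}$, where $k=n-2m-1\ge0$. By Proposition 2.1(b), $h_k[M]$ is the image of a class
$$y\in\pi_n(S^{k\sigma}\wedge E\wedge E)_{hC_2}.$$

Let $K$ be the $m$-skeleton of a triangulation of $M$. Write $E_K$ and $Q_K$ for the spectra of $(K,S^\nu|_K)$. Since $E/E_K$ is $(m+1)$-connective, the spectrum
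$$\big(S^{k\sigma}\wedge(E/E_K)^{\wedge2}\big)_{hC_2}$$
is $(n+1)$-connective. Hence $y$ lifts to $(S^{k\sigma}\wedge P)_{hC_2}$, where $P$ is the fibre of $E\wedge E\to(E/E_K)^{\wedge2}$.

The cofibre of $E_K\wedge E_K\to P$ is induced from $E_K\wedge E/E_K$. The map $\epsilon$ is null on induced spectra, because it is null nonequivariantly. So $\epsilon y$ lifts to
$$\pi_n(S^{(k+1)\sigma}\wedge E_K\wedge E_K)_{hC_2}.$$
The map $E_K\wedge E_K\to Q$ factors through $Q_K$. Lemma 6.1 therefore gives
$$h_{n-d}[M]=\epsilon^{2m-d+1}h_k[M]=0 .$$
Finally $n>2m\ge2d+3$, so Proposition 2.1(a) applies. ∎

**Proof of Corollary C.** (1) Consider the integers $n<2^q$, and put $r=\lceil\log_2(q+1)\rceil$, so that $\alpha(n)<2^r$. All but a proportion at most $2^{-r}$ of them have a zero binary digit in one of the positions $r,\dots,2r-1$. For such $n$, adding a nonnegative integer less than $2^r$ changes no digit in position $2r$ or higher. Hence $\alpha^*(n)\ge\alpha(n)-2r$.

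Theorem A now gives the lower bound on a set of density one, and (1.1) gives the upper bound. By the law of large numbers, $\alpha(n)\sim\frac12\log_2n$ on a set of density one.

(2) By Cohen's theorem we may take $b=\alpha(n)$ in Theorem B. The converse implication is (1.1).

(3) By Hirsch's immersion theorem, a stably parallelizable $n$-manifold immerses in $\mathbb R^{n+1}$. Take $b=n-1$ in Theorem B. ∎
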